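\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint,hyperref}
\numberwithin{equation}{section}

\newcommand{\Rm}{{\rm Rm}}
\newcommand{\Ric}{{\rm Ric}}
\newcommand{\Vol}{{\rm Vol}}
\newcommand{\Id}{{\rm Id}}
\newcommand{\R}{\mathbb R}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\begin{document}

\title[Rigidity for collapsed Ricci-flat $4$-manifolds]{Volume monotonicity and rigidity for collapsed Ricci-flat $4$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The $\epsilon$-regularity theorem of Cheeger-Tian describes the collapse of Einstein $4$-manifolds whose $L^2$ curvature is bounded. We study collapse to dimension three without such a bound. We prove that there is a universal $\epsilon$ with the following property: a closed Ricci-flat $4$-manifold is flat if every point is the center of some ball which is $\epsilon$-close, relative to its radius, to a ball in $\R^3$. Nothing is assumed about curvature, volume, diameter or topology. In particular, nonflat closed Ricci-flat $4$-manifolds cannot converge to a closed Riemannian $3$-manifold. The main tool is a two-scale inequality for the entropy of the heat kernel. It holds under nonnegative Ricci curvature in all dimensions and, unlike the Bishop-Gromov inequality, remains sharp under collapse. We use it to prove an $\epsilon$-regularity estimate in which the small quantity is the drop in length of the collapsing circle.
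\end{abstract}

\maketitle

\section{Introduction}

Much of what is known about collapsing Einstein $4$-manifolds rests on the following result of Cheeger-Tian \cite{ChTi}.

\begin{theorem}[Cheeger-Tian]\label{t:CT}
There are universal constants $\epsilon$ and $C$ with the following property. Let $(M^4,g)$ be complete with $\Ric=\lambda g$ and $|\lambda|\le3$. If $r\le1$ and $\int_{B_r(p)}|\Rm|^2\le\epsilon$, then $|\Rm|\le Cr^{-2}$ on $B_{r/2}(p)$.
\end{theorem}

Ge-Jiang \cite{GeJi} obtained versions of this estimate for shrinking Ricci solitons and Ricci flows, and showed that it fails in higher dimensions. On a closed Einstein $4$-manifold the $L^2$ curvature is a fixed multiple of the Euler characteristic. So if $\chi(M_i)$ is bounded, Theorem \ref{t:CT} says that $M_i$ collapses with locally bounded curvature off finitely many points. This is the starting point of Sun-Zhang's classification \cite{SuZh} of the collapsed limits of hyperk\"ahler K3 surfaces. It is also the starting point of Lott's work \cite{Lo} on general holonomy, which requires further assumptions on the limit.

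For closed Ricci-flat $4$-manifolds, Cheeger-Naber \cite{ChNa} bound $\chi$ in the noncollapsed case, but no general bound is known. For positive Einstein constant there is none, by recent examples of Ozuch \cite{Oz}. Without such a bound the points of curvature concentration may become dense, and then Theorem \ref{t:CT} gives no information on any ball of definite size. For instance, it does not decide whether the round $S^3$ is a limit of Ricci-flat $4$-manifolds.

Our main result needs no bound of this kind. We write $B^3_r$ for the ball of radius $r$ in $\R^3$, and $d_{GH}$ for the pointed Gromov-Hausdorff distance.

\begin{theorem}[Rigidity]\label{t:main}
There is a universal constant $\epsilon>0$ with the following property. Let $(M^4,g)$ be a closed connected Ricci-flat manifold. Suppose that for every $x\in M$ there is a radius $r=r(x)>0$ with
\begin{align}\label{e:hyp}
d_{GH}\big(B_r(x),B^3_r\big)\le\epsilon r.
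\end{align}
Then $(M,g)$ is flat.
\end{theorem}

\begin{remark}
Condition \eqref{e:hyp} is imposed at a single scale, which may depend on the point in an arbitrary way. It does not by itself control the topology or the curvature of $B_r(x)$. For example, it holds at every point of every multi-Taub-NUT space.
\end{remark}

\begin{corollary}\label{c:limit}
Suppose that closed Ricci-flat $4$-manifolds $M_i$ converge in the Gromov-Hausdorff sense to a compact space $X$, and that $\R^3$ is one of the tangent cones at every point of $X$. Then $M_i$ is flat for all large $i$. In particular this holds if $X$ is a closed Riemannian $3$-manifold.
\end{corollary}

\begin{remark}
The corollary is false if $\Ric=0$ is weakened to $|\Ric|\to0$, by examples of Anderson \cite{An92}. It is also false if $X$ is allowed eight singular points, by examples of Foscolo \cite{Fo}. See Section \ref{s:examples}. We do not treat singular limits, and we do not prove a general bound on $\chi$. See Section \ref{s:discussion}.
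\end{remark}

With bounded curvature, results of this type come from the Bochner formula for the local Killing field along the collapsing circle, applied where the circle is longest; compare \cite{Ro,Lo}. Without it, one has to show that the circle cannot be longest next to a region of large curvature. For one isolated ALF bubble this is a positive mass statement, as in Minerbe \cite{Mi}. Here the bubbles may cluster on arbitrarily many scales, and we replace the mass by a monotone quantity.

Let $p_t$ be the heat kernel of $\partial_t-\Delta$ and $d\nu_{x,t}=p_t(x,\cdot)\,d\Vol$. Set
\begin{align*}
S(x,t)=-\int\log p_t(x,\cdot)\,d\nu_{x,t},\qquad I=\partial_tS,\qquad G_x(t,s)=\int S(y,s)\,d\nu_{x,t}(y).
\end{align*}
Up to a bounded error, $S(x,t)$ is $\log\Vol(B_{\sqrt t}(x))$. Thus $G_x(t,s)$ measures the volume of a typical ball of radius $\sqrt s$ at distance about $\sqrt t$ from $x$.

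\begin{theorem}[Two-scale entropy inequality]\label{t:entropy}
Let $(M^n,g)$ be closed and connected with $\Ric\ge0$. Then for all $x\in M$ and $s,t>0$,
\begin{align}\label{e:entropy}
(t+s)^2I(x,t+s)-t^2I(x,t)\le s^2\partial_sG_x(t,s)+2st\,\partial_tG_x(t,s).
\end{align}
\end{theorem}

The dimension does not appear in \eqref{e:entropy}, and equality holds on $\R^k$ for every $k$. This is why the inequality stays sharp under collapse.

\begin{remark}
The function $S+tI$ is, up to an explicit function of $t$, Ni's version \cite{Ni} of Perelman's entropy \cite{Pe}. The proof of \eqref{e:entropy} is in the spirit of the dimensional gradient estimate of Bakry-Ledoux \cite{BaLe}, with the heat kernel supplying the dimension. The relation between the volume density of a collapsed space and the trace of the Hessian, which lies behind it, appears in Brena-Gigli-Honda-Zhu \cite{BGHZ}.
\end{remark}

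\subsection*{Organization of the paper}
Section \ref{s:prelim} collects standard estimates and proves a lemma on splitting maps. In Section \ref{s:mono} we prove Theorem \ref{t:entropy} and integrate it to an almost monotonicity formula. Section \ref{s:rigidity} contains the $\epsilon$-regularity estimate, Proposition \ref{p:eps}, and the proofs of Theorem \ref{t:main} and Corollary \ref{c:limit}. Examples are given in Section \ref{s:examples}, and Section \ref{s:discussion} explains where the method stops.

\section{Preliminaries}\label{s:prelim}

All manifolds in this section are closed and connected with $\Ric\ge0$. We write $V(x,r)=\Vol(B_r(x))$ and $\omega_3=4\pi/3$, and $S^1_L$ is the circle of length $L$. Volume doubling and the Poincar\'e inequality are used without comment.

\subsection{Heat kernel estimates}
Let $P_t$ be the heat semigroup and $h_{x,t}=-\log p_t(x,\cdot)$. By Li-Yau \cite{LiYa} and Hamilton \cite{Ha}, for every $\delta>0$ and with $d=d(x,\cdot)$,
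\begin{align}
\Big|h_{x,t}-\frac{d^2}{4t}-\log V(x,\sqrt t)\Big|&\le\delta\frac{d^2}t+C(n,\delta),\label{e:LY}\\
t|\nabla h_{x,t}|^2+t|\Delta h_{x,t}|&\le C(n)\Big(1+\frac{d^2}t\Big).\label{e:Ham}
\end{align}
With $h=h_{x,t}$ we have
\begin{align*}
I=\int|\nabla h|^2d\nu_{x,t}=\int\Delta h\,d\nu_{x,t},\qquad
\partial_tI=\int(2\Delta h-|\nabla h|^2)(|\nabla h|^2-\Delta h)\,d\nu_{x,t}.
\end{align*}
Together with the Bochner formula and the Li-Yau inequality, this gives
\begin{align}\label{e:S}
|S(x,t)-\log V(x,\sqrt t)|\le C,\qquad 0\le I\le\frac n{2t},\qquad -\frac C{t^2}\le\partial_tI\le0,
\end{align}
and $S\le\frac n2\log(4\pi et)$. Heat kernels converge under measured Gromov-Hausdorff convergence \cite{Di}. By \eqref{e:LY}, so does $S(x,t)-\log V(x,1)$. Since $S$ is concave in $t$, so does $I$ when the limit is Euclidean.

In dimension four we use the normalization
\begin{align}
\phi(x,t)=S(x,t)-\tfrac32\log(4\pi et)\le\tfrac12\log(4\pi et).
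\end{align}
The quantity $e^\phi$ scales like a length. On $\R^3\times S^1_L$ we have $\phi\le\log L$, and $\phi\to\log L$ as $t\to\infty$.

\subsection{Elliptic estimates}
We use the weak Harnack inequality in the following form. If $v\ge0$ and $\Delta v\le\kappa$ on $B_{2r}(x)$, with $\kappa\ge0$ constant, then
\begin{align}\label{e:Harnack}
\fint_{B_r(x)}v\le C(n)\Big(\inf_{B_r(x)}v+\kappa r^2\Big).
\end{align}
On a Ricci-flat $4$-manifold, the contraction of $\Rm$ with a vector $Y$ has norm $\frac12|\Rm||Y|$. The Hessian of a harmonic function $u$ satisfies $\Delta\nabla^2u=\Rm*\nabla^2u$. So if $|\Rm|\le C_0r^{-2}$ on $B_{3r}(x)$, the mean value inequality, interior estimates on local covers and the Ricci identity give
\begin{align}\label{e:elliptic}
\sup_{B_{2r}(x)}\big(|\nabla^2u|+r|\Rm||\nabla u|\big)\le C(C_0)\Big(\fint_{B_{3r}(x)}|\nabla^2u|^2\Big)^{1/2}.
\end{align}
The curvature radius $r_\Rm(x)$ is the supremum of all $r$ with $|\Rm|\le r^{-2}$ on $B_r(x)$. On a nonflat manifold it is finite and $1$-Lipschitz.

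\subsection{Splitting maps}
For a map $u$ to $\R^3$ let $H=(\langle\nabla u^a,\nabla u^b\rangle)$. Let $(M_i^4,x_i)$ be a convergent sequence of pointed Ricci-flat manifolds. We recall the following facts from \cite{ChCo0,ChCo1,ChCo3,An90}; see also \cite{ChNa}.
\begin{enumerate}
\item[(C1)] The limit has the form $\R^3\times Y$ if and only if on every fixed ball there are harmonic maps $u_i$ with $\fint(|H-\Id|+|\nabla^2u_i|^2)\to0$. The $u_i$ then subconverge to the projection onto an $\R^3$ factor, and the renormalized limit measure is a product with Lebesgue measure.
\item[(C2)] The limit has Hausdorff dimension at most $3$ if $V(x_i,1)\to0$, and dimension $4$ otherwise. If it is $\R^3\times Y$ and $Y$ is not a point, then $Y$ is a line or a circle and the convergence is smooth.
\item[(C3)] Let $\mathfrak m$ be the renormalized limit measure. At $\mathfrak m$-almost every point $z$ there is $k$ such that the tangent cone is unique and equal to $\R^k$, and $\liminf_{r\to0}r^{-k}\mathfrak m(B_r(z))>0$.
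\end{enumerate}

The next lemma will be applied twice, once with each term on the right of \eqref{e:Dini}.

\begin{lemma}\label{l:split}
Let $(M_i^4,y_i)$ be Ricci-flat and converge to $\R^3$, and put $f_i=V(y_i,1)/\omega_3$. Let $R_i\to\infty$ and $\epsilon_i\to0$. Let $u_i:B_{R_i}(y_i)\to\R^3$ be harmonic, with $\fint_{B_1(y_i)}|H-\Id|\to0$ and
\begin{align}\label{e:Dini}
\int_{B_r(y_i)}|\nabla^2u_i|^2\le\epsilon_i^2\big(V(y_i,r)+f_i^2\big)\qquad\text{for }0<r\le R_i.
\end{align}
Then the following hold.
\begin{enumerate}
\item $(M_i,f_i^{-2}g_i,y_i)$ converges smoothly to $\R^3\times S^1_1$.
\item Uniformly for $f_i\le r\le1$, we have $V(y_i,r)\ge cf_ir^3$ and $\fint_{B_r(y_i)}|H-\Id|\to0$.
\item $\sup_{0<s\le1}\phi(y_i,s)\le\log f_i+o(1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Normalize $u_i(y_i)=0$. Then $u_i$ converges to an isometry of $\R^3$, and $|\nabla u_i|\le C$ on $B_{10}(y_i)$. Fix $\psi\in C_c^\infty(B^3_1)$ with $\psi\ge0$, $\psi(0)>0$ and $\int\psi=1$, and put
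\begin{align*}
D(r)=r^{-3}\int_{B_{5r/2}(y_i)}\psi(u_i/r).
\end{align*}
Let $r_i$ be the smallest number such that for all $r\in[r_i,1]$,
\begin{align}\label{e:stop}
|u_i|\ge r\ \text{ on }\{2r<d(y_i,\cdot)<3r\},\qquad f_i/2\le D(r)\le2f_i.
\end{align}
Then $r_i\to0$ and $D(1)=(1+o(1))f_i$. For $r\in[r_i,1]$ the volume $V(y_i,r)$ is comparable to $r^3D(r)$, hence to $f_ir^3$. Since $V(y_i,r)\le Cr^4$, we get $r_i\ge cf_i$. Let $H_r$ be the average of $H$ on $B_{3r}(y_i)$. By \eqref{e:Dini},
\begin{align}\label{e:osc}
\fint_{B_{3r}(y_i)}|H-H_r|\le C\epsilon_i\big(r+\sqrt{f_i/r}\big)\qquad\text{for }r_i\le r\le1.
\end{align}
The sum of the right side over dyadic $r$ tends to zero, so $H_r\to\Id$ uniformly.

The vector field $\psi(u_i/r)\,u_i^a(H_r^{-1})_{ab}\nabla u_i^b$ vanishes near $\partial B_{5r/2}(y_i)$. With $\xi=u_i/r$, its divergence is $3\psi(\xi)+\xi\cdot\nabla\psi(\xi)+O(|H-H_r|)$. Integrating it gives
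\begin{align*}
|rD'(r)|\le CD(r)\fint_{B_{3r}(y_i)}|H-H_r|.
\end{align*}
Hence $D(r)=(1+o(1))f_i$ on $[r_i,1]$. So it is the first condition in \eqref{e:stop} that fails just below $r_i$. There is therefore a point at distance between $2r_i$ and $3r_i$ from $y_i$ where $|u_i|\le r_i$.

By (C1), any limit at scale $r_i$ has the form $\R^3\times Y$, and we have just seen that $Y$ is not a point. By \eqref{e:stop} with $r=2r_i$, it is not a line. So $Y=S^1_L$ and the convergence is smooth. For large fixed $\Lambda$ we have $D(\Lambda r_i)/r_i\to L$. Thus $f_i/r_i\to L$, which proves (1) and (2).

For (3), take any sequence $s_i\in(0,1]$. If $s_i/f_i^2\to\infty$, then by \eqref{e:stop} the limit at scale $\sqrt{s_i}$ is $\R^3$. The estimate for $D$ then gives $\phi(y_i,s_i)=\log f_i+o(1)$. If $s_i/f_i^2$ has a positive finite limit, use (1). If it tends to zero, use $\phi\le\frac12\log(4\pi es_i)$.
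\end{proof}

\section{The monotonicity formula}\label{s:mono}

For a smooth function $w$ put $\cB_s(w)=P_s|\nabla w|^2-|\nabla P_sw|^2$. At each point this is a quadratic form in $w$. By the Bochner formula,
\begin{align}\label{e:Bochner}
\cB_s(w)\ge2\int_0^sP_{s-\sigma}|\nabla^2P_\sigma w|^2\,d\sigma\ge0.
\end{align}
We define the defect
\begin{align}
\cD_x(t,s)=\int\cB_s\Big(h_{x,t+s}-\frac s{t+s}h_{y,s}\Big)(y)\,d\nu_{x,t}(y)\ge0.
\end{align}
On Euclidean space the function inside $\cB_s$ is affine, and the defect vanishes.

\subsection{Proving Theorem \ref{t:entropy}}
We prove the stronger inequality
\begin{align}\label{e:strong}
(t+s)^2I(x,t+s)-t^2I(x,t)+(t+s)^2\cD_x(t,s)\le s^2\partial_sG_x+2st\,\partial_tG_x.
\end{align}
Put $h=h_{x,t+s}$, $\kappa=s/(t+s)$, $a=t/(t+s)$ and $w_y=h-\kappa h_{y,s}$. Integration by parts against $p_s(y,\cdot)$ gives
\begin{align}\label{e:first}
P_s|\nabla w_y|^2(y)=P_s|\nabla h|^2(y)-2\kappa P_s\Delta h(y)+\kappa^2I(y,s).
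\end{align}
Since $\int\nabla_yp_s(y,z)\,dz=0$, the gradient of $P_sh_{y,s}$ at $y$ equals $\nabla S(y,s)$. Therefore, at $y$,
\begin{align}\label{e:second}
|\nabla P_sw_y|^2\ge2a\big\langle\nabla h_{x,t},\nabla P_sh-\kappa\nabla S(\cdot,s)\big\rangle-a^2|\nabla h_{x,t}|^2.
\end{align}
We integrate both formulas against $\nu_{x,t}$, using $\int\langle\nabla h_{x,t},\nabla v\rangle d\nu_{x,t}=\int\Delta v\,d\nu_{x,t}$ and the semigroup property. Each of the three functions $P_s|\nabla h|^2$, $P_s\Delta h$ and $\langle\nabla h_{x,t},\nabla P_sh\rangle$ has integral $I(x,t+s)$. The function $\langle\nabla h_{x,t},\nabla S(\cdot,s)\rangle$ has integral $\partial_tG_x$, and $I(\cdot,s)$ has integral $\partial_sG_x$. Subtracting \eqref{e:second} from \eqref{e:first}, we obtain
\begin{align*}
\cD_x(t,s)\le(1-2\kappa-2a)I(x,t+s)+\kappa^2\partial_sG_x+2a\kappa\,\partial_tG_x+a^2I(x,t).
\end{align*}
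Since $\kappa+a=1$, this is \eqref{e:strong}.\qed

\subsection{The almost monotone quantity}
Let $n=4$. For $t\ge\tau>0$ put $s(t)=\sqrt{\tau t}$ and
\begin{align}\label{e:q}
q_{x,\tau}(t)=2\int\phi(y,s(t))\,d\nu_{x,t}(y)-\partial_t\big(t\phi(x,t)\big).
\end{align}
On $\R^3\times S^1_L$ this is close to $\log L$ as soon as $s(t)\gg L^2$.

\begin{proposition}\label{p:mono}
For $\tau\le t_1\le t_2$,
\begin{align}\label{e:mono}
q_{x,\tau}(t_1)+\int_{t_1}^{t_2}\frac t{s(t)}\,\cD_x(t,s(t))\,dt\le q_{x,\tau}(t_2)+C\frac{s(t_1)}{t_1}.
\end{align}
\end{proposition}

\begin{proof}
Let $W=S(x,\cdot)+tI(x,\cdot)$. Then $(t^2I)'=tW'$, and $|W'|\le C/t$ by \eqref{e:S}. The difference between $q_{x,\tau}(t)$ and $2G_x(t,s(t))-W(t)$ is independent of $t$. Since $s'=s/2t$, dividing \eqref{e:strong} by $st$ gives
\begin{align*}
\frac d{dt}\,2G_x(t,s(t))-\frac ts\cD_x
&\ge\int_0^1\Big(1+\frac{\theta s}t\Big)W'(t+\theta s)\,d\theta\\
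&\ge\frac d{dt}\int_0^1W(t+\theta s)\,d\theta-\frac{Cs}{t^2}.
\end{align*}
Now integrate, and use $|W(t+\theta s)-W(t)|\le Cs/t$ and $\int_{t_1}^\infty s(t)t^{-2}dt=2s(t_1)/t_1$.
\end{proof}

\section{$\epsilon$-regularity and rigidity}\label{s:rigidity}

Suppose that Theorem \ref{t:main} is false. Then there are nonflat closed Ricci-flat manifolds $M_i^4$ satisfying \eqref{e:hyp} with $\epsilon_i\to0$. Multiplying the radii by $\sqrt{\epsilon_i}$, we obtain radii $r_i(x)$ such that
\begin{align}\label{e:seq}
\big(M_i,r_i(x_i)^{-2}g_i,x_i\big)\to\R^3\qquad\text{for every choice of }x_i\in M_i.
\end{align}
We keep this sequence throughout the section.

\subsection{Choosing the scale}
We first normalize the metrics so that the longest collapsing circle has length one.

\begin{proposition}\label{p:top}
After passing to a subsequence and rescaling the metrics, the following hold.
\begin{enumerate}
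\item There are $y_i\in M_i$ with $(M_i,y_i)\to\R^3\times S^1_1$ smoothly.
\item There are $\delta_i\to0$ such that $q_{x,\tau}(r_i(x)^2)\le\delta_i$ for all $x\in M_i$ and $\tau\le r_i(x)^2$.
\end{enumerate}
\end{proposition}

\begin{proof}
The function $\phi$ tends to $-\infty$ as $t\to0$ and as $t\to\infty$. We rescale so that its maximum on $M_i\times(0,\infty)$ is $0$. Let $\mathcal L$ be the set of $L>0$ such that $\R^3\times S^1_L$ is a smooth pointed limit of a subsequence. Then $\mathcal L\subset(0,1]$.

Consider any points $x_i$ and radii $r_i$ with $(M_i,r_i^{-2}g_i,x_i)\to\R^3$, and put $f_i=\exp\phi(x_i,r_i^2)\le1$. Take splitting maps at scale $r_i$ from (C1), on balls whose radii grow slowly. By the maximal inequality there are sets $E_i$ with $e_i:=1-\nu_{x_i,r_i^2}(E_i)\to0$, at whose points Lemma \ref{l:split} applies with only the first term in \eqref{e:Dini}. Part (1) of that lemma shows that
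\begin{align}\label{e:inL}
\text{every positive subsequential limit of $f_i$ belongs to }\mathcal L.
\end{align}
Use part (3) on $E_i$, and $\phi\le0$ on its complement. Since $t\partial_t\phi(x_i,t)\to0$ at $t=r_i^2$, we get
\begin{align}\label{e:qtop}
q_{x_i,\tau}(r_i^2)\le(1-2e_i)\log f_i+o(1),\qquad\text{uniformly in }\tau\le r_i^2.
\end{align}

We claim that $\mathcal L\ne\emptyset$. Choose $x_i$ and $\tau_i$ with $\phi(x_i,\tau_i)=0$. Then $\tau_i\ge c$.

Suppose first that $\tau_i$ stays bounded along a subsequence. Then $V(x_i,1)\ge c$, so $r_i(x_i)\to\infty$. By \eqref{e:LY}, \eqref{e:S} and doubling, $q_{x_i,\tau_i}(\tau_i)\ge-C$. Now \eqref{e:mono} and \eqref{e:qtop}, with $r_i=r_i(x_i)$, give $f_i\ge c$. The claim follows from \eqref{e:inL}.

Suppose next that $\tau_i\to\infty$. Then $V(x_i,\sqrt{\tau_i})$ is comparable to $\tau_i^{3/2}$, and all balls satisfy $V(y,r)\le Cr^3$. So a limit at scale $\sqrt{\tau_i}$ is collapsed, and its measure satisfies $\mathfrak m(B_r(z))\le Cr^3$. At a point as in (C3) this forces $k=3$. A diagonal argument yields points and radii as above with $f_i\ge c$, and the claim again follows from \eqref{e:inL}.

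By another diagonal argument, $L_*=\sup\mathcal L$ belongs to $\mathcal L$. Pass to a subsequence which realizes it. By \eqref{e:inL} we have $\limsup f_i\le L_*$ for every choice of $x_i$, so the right side of \eqref{e:qtop} is at most $\log L_*+o(1)$. Dividing all lengths by $L_*$ gives (1) and (2).
\end{proof}

\subsection{Estimates at regular points}
Suppose that $|\Rm|\le R^{-2}$ on $B_R(x)$. Pull the metric back by $\exp_x$ to a ball in $T_xM$. Geodesic loops at $x$ which are short compared with $R$ act on this local cover by local isometries. Powers of a loop are understood in this sense; see \cite{BuKa}.

\begin{definition}
Let $\rho\ge R\ge100$. A point $x$ is \emph{$(R,\rho)$-regular} if
\begin{enumerate}
\item $|\Rm|\le\rho^{-2}$ on $B_R(x)$;
\item a shortest geodesic loop $\gamma$ at $x$ has length $\ell(x)\in[\frac14,4]$, and its holonomy $A$ satisfies $|A-\Id|\le\rho^{-1}$;
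\item every geodesic loop at $x$ of length at most $R/10$ is a power of $\gamma$.
\end{enumerate}
For a large number $T$, let $\Omega\subset M_i$ be the set of $(T,T)$-regular points with $\frac12\le\ell\le2$.
\end{definition}

Along a path, the holonomy of $\gamma$ changes at a rate at most $C\ell|\Rm|$, and $|\nabla\ell|\le C|A-\Id|$. Hence there is a small universal $b>0$ such that every point within distance $bT$ of $\Omega$ is $(bT,bT)$-regular. At such points the shortest loop is unique up to orientation and varies smoothly.

We first construct an almost Killing field. Fix an integer $m\ge2$, to be chosen in Subsection \ref{ss:proof}. Choose $c_1,\dots,c_m$ such that $\sum_jc_j(P(j)-P(-j))=P'(0)$ for all polynomials $P$ of degree at most $2m$. At $(bT,bT)$-regular points define, on the local cover,
\begin{align}
X(y)=\sum_{j=1}^mc_j\big(\exp_y^{-1}(\gamma^jy)-\exp_y^{-1}(\gamma^{-j}y)\big),\qquad N=|X|^2.
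\end{align}
The field $X$ is defined up to sign, and $N$ is a smooth function. From now on constants may depend on $m$ unless they are called universal, and $T$ is large depending on $m$.

\begin{lemma}\label{l:Killing}
Let $r\ge bT$. Suppose that $|\Rm|\le r^{-2}$ on $B_r(y)$ and that all points of $B_r(y)$ are $(bT,bT)$-regular. Then on $B_{r/2}(y)$ we have $|\nabla^jX|\le C_jr^{-j}$ and
\begin{gather}
|N-\ell^2|\le Cr^{-2},\qquad \Delta N\ge2|\nabla X|^2-Cr^{-2m-2},\label{e:N}\\
|\Rm|\le C|\nabla^2X|+Cr^{-2m-2}.\label{e:RmX}
\end{gather}
\end{lemma}

\begin{proof}
Rescale so that $r=1$, and put $\varepsilon=1/r$. Work in normal coordinates on a local cover of fixed small radius. The metric is bounded there with all derivatives. The isometry $\gamma$ moves every point by at most $4\varepsilon$. So its $1$-jet at the origin is $O(\varepsilon)$-close to that of the identity, and hence $\gamma={\rm id}+O(\varepsilon)$ in every $C^k$ norm.

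Let $\Phi^Z_\theta$ denote the flow of a vector field $Z$. Set $Z_1=\gamma-{\rm id}$ and $Z_{j+1}=Z_j+\gamma-\Phi_1^{Z_j}$. Each step gains a factor $\varepsilon$. So on a smaller ball there is $Z=O(\varepsilon)$ with $\Phi_1^Z=\gamma+O(\varepsilon^{2m+1})$ in every $C^k$ norm.

Apply the difference formula with coefficients $c_j$ to the two curves $\theta\mapsto\exp_z^{-1}\Phi_\theta^Z(z)$ and $\theta\mapsto(\Phi_\theta^Z)^*g$. Their derivatives of order $2m+1$ are $O(\varepsilon^{2m+1})$. The first curve gives $X=Z+O(\varepsilon^{2m+1})$. The second equals $g+O(\varepsilon^{2m+1})$ at the integers $|j|\le m$, and so gives $\mathcal L_Zg=O(\varepsilon^{2m+1})$. Thus $\mathcal L_Xg=O(\varepsilon^{2m+1})$ with all derivatives.

The Bochner formula and the identity $\nabla^2X=\Rm*X+O(|\nabla\mathcal L_Xg|)$ give the estimates for $\Delta N$ and $\Rm$. Finally, the orbit of $Z$ for $0\le\theta\le1$ has bounded geodesic curvature, and its length is $|X|+O(\varepsilon^{2m+1})$. Its chord therefore has length $|X|(1+O(\varepsilon^2))$, which gives the estimate for $N-\ell^2$.
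\end{proof}

Next we evaluate the monotone quantity at a regular point. It is essential that the error below is of second order in $\sqrt t/\rho$.

\begin{lemma}\label{l:bottom}
Let $bT\le\rho\le T^{1.1}$, and suppose that all points of $B_{T^{0.8}}(x)$ are $(T^{0.8},\rho)$-regular. Then for $T^{0.01}\le s\le t\le2\rho$,
\begin{align}
\big|\phi(x,t)-\log\ell(x)\big|+\Big|\int\phi(y,s)\,d\nu_{x,t}(y)-\log\ell(x)\Big|\le C\,T^{0.01}\rho^{-1}.
\end{align}
\end{lemma}

\begin{proof}
Put $L=\sqrt t\log T$. We write $\mathcal E$ for any quantity bounded by $C(\log T)^Ct\rho^{-2}$. Since $V(x,1)\ge c$, volume comparison and \eqref{e:LY} show that the complement of $B_L(x)$ contributes $O(T^{-100})$ to the integrals in question.

Use normal coordinates $z$ on the local cover. For $|z|\le10L$ the metric is Euclidean up to $O(L^2\rho^{-2})$. There, $\gamma$ differs by $O(L^2\rho^{-2})$ from the Euclidean motion determined by its $1$-jet at the origin. This motion is the time one map of a field $z\mapsto v+\Theta z$, where $\Theta$ is skew, $|\Theta|\le C/\rho$ and $|v|=\ell(x)+O(\rho^{-2})$.

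Let $z(\xi,\theta)$ be the image of $\xi\in v^\perp$ under the flow of this field for time $\theta$. Put $\lambda(\xi)=\langle v,\Theta\xi\rangle/|v|^2$, which is linear in $\xi$ and satisfies $\lambda^2=\mathcal E$. For $|\xi|,|\theta|\le CL$,
\begin{align*}
z&=\xi+\theta(v+\Theta\xi)+\tfrac12\theta^2\Theta v+O(L^3\rho^{-2}),\\
|z|^2&=|\xi|^2+\theta^2|v|^2(1+\lambda)+O(L^4\rho^{-2}),\\
d\Vol&=\ell(x)(1+\lambda+\mathcal E)\,d\xi\,d\theta.
\end{align*}
For $|k|\le CL$, the power $\gamma^k$ acts as $\theta\mapsto\theta+k$ up to an error $O(|k|L^2\rho^{-2})$. In particular $0\le\theta<1$ is a fundamental domain, up to a layer of width $\mathcal E$. On this domain $\log\ell=\log\ell(x)+\lambda+\mathcal E$.

By the parametrix expansion, the heat kernel of the local cover based at the origin is $(4\pi t)^{-2}e^{-|z|^2/4t}(1+\mathcal E)+O(T^{-200})$. The heat kernel of $M_i$ is its sum over the powers of $\gamma$, up to $O(T^{-100})$. Since $t\ge T^{0.01}$, Poisson summation gives
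\begin{align*}
p_t(x,\cdot)=\ell(x)^{-1}(4\pi t)^{-3/2}e^{-|\xi|^2/4t}\big(1-\tfrac12\lambda+\mathcal E\big)+O(T^{-100}).
\end{align*}
Terms linear in $\lambda$ are odd in $\xi$ and integrate to zero. Hence
\begin{align*}
\phi(x,t)=\log\ell(x)+\mathcal E,\qquad\int_{B_L(x)}\log\ell\,d\nu_{x,t}=\log\ell(x)+\mathcal E.
\end{align*}
The first formula used only the regularity of $x$ itself. Applying it also at $(y,s)$ for $y\in B_L(x)$ proves the lemma.
\end{proof}

Let $x$ and $\rho$ be as in Lemma \ref{l:bottom}, and put
\begin{align}
\eta=T^{0.01}\rho^{-1},\qquad\tau=T^{0.02}\rho^{-1}.
\end{align}
For $t\in[\rho,2\rho]$ we have $T^{0.01}\le s(t)\le2T^{0.01}$. The average of $\partial_t(t\phi)$ over this interval is $2\phi(x,2\rho)-\phi(x,\rho)$. So the average of $q_{x,\tau}$ over it is $\log\ell(x)+O(\eta)$. Since $V(x,1)\ge c$, \eqref{e:seq} shows that $r_i(x)\to\infty$ uniformly for such $x$. We average \eqref{e:mono} over $t_1\in[\rho,2\rho]$, with $t_2=r_i(x)^2$, and use Proposition \ref{p:top}. For all $i\ge i_0(T)$ this gives
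\begin{align}\label{e:key}
\log\ell(x)+\int_{2\rho}^{T^2}\frac t{s(t)}\,\cD_x(t,s(t))\,dt\le C\eta.
\end{align}

\subsection{$\epsilon$-regularity with almost maximal circle length}
By \eqref{e:key}, the defect is small wherever $\ell$ is almost $1$. Comparing four base points turns this into a splitting map.

\begin{lemma}\label{l:map}
Let $x\in\Omega$ with $N(x)\ge1-T^{-1.1}$, and let $i\ge i_0(T)$. Let $bT\le\rho\le T^{1.1}$, and suppose that all points of $B_{bT}(x)$ are $(T^{0.8},\rho)$-regular. Then for every $R\in[1,T]$ there is a harmonic map $u:B_{RT}(x)\to\R^3$ with
\begin{align}\label{e:map}
\fint_{B_{RT}(x)}\big(|H-\Id|^2+T^2|\nabla^2u|^2\big)\le C(R)\,\eta.
\end{align}
\end{lemma}

\begin{proof}
Estimate \eqref{e:key} holds at all points of $B_{bT/2}(x)$. By \eqref{e:N}, the function $1+C\eta-N$ is nonnegative there, its Laplacian is at most $CT^{-6}$, and its value at $x$ is at most $C\eta$. By \eqref{e:Harnack}, its average on $B_{bT/4}(x)$ is at most $C\eta$.

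Let $e_1,e_2,e_3\in T_xM_i$ be orthonormal and orthogonal to $\gamma'(0)$, and put $e_0=0$. Fix a small universal $b_1\ll b$. For $j=0,\dots,3$, choose $x_j$ within distance $b_1^2T$ of $\exp_x(b_1Te_j)$ with $N(x_j)\ge1-C\eta$. By the regularity of $x$,
\begin{align}\label{e:dist}
d(x_j,x_k)=b_1T\big(|e_j-e_k|+O(b_1)\big).
\end{align}
Fix a small universal $\beta\ll b_1^2$. By \eqref{e:key} at the four points, there is $t\in[\beta T^2,2\beta T^2]$ such that, with $s=s(t)$,
\begin{align}\label{e:smalldefect}
\sum_{j=0}^3\cD_{x_j}(t,s)\le C\eta sT^{-4}.
\end{align}
Note that $s\le CT^{0.51}$.

For $j=1,2,3$ put $w_j=h_{x_j,t+s}-h_{x_0,t+s}$. This is the difference of the functions appearing in $\cD_{x_j}$ and $\cD_{x_0}$, because the terms $h_{y,s}$ cancel. Since $\cB_s$ is a nonnegative quadratic form, \eqref{e:smalldefect} and \eqref{e:LY} give $\fint_{B_{3RT}(x)}\cB_s(w_j)\le C(R)\eta sT^{-4}$. By \eqref{e:Bochner} there is $\sigma\in[0,s]$ such that $U=T(P_\sigma w_1,P_\sigma w_2,P_\sigma w_3)$ satisfies
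\begin{align}\label{e:HessU}
T^2\fint_{B_{2RT}(x)}|\nabla^2U|^2\le C(R)\eta.
\end{align}

We check that $U$ is nondegenerate. By \eqref{e:Ham}, $|\nabla U|\le C(R)$ on $B_{2RT}(x)$, and $|P_\sigma w_j-w_j|\le Cs/t$ on $B_T(x)$. By \eqref{e:LY} and \eqref{e:dist}, for $b_1$ and then $\beta$ small enough,
\begin{align*}
\Big|\frac{2t}{(b_1T)^2}\big(w_j(x_k)-w_j(x_0)\big)+\delta_{jk}\Big|\le\frac1{10}\qquad(1\le j,k\le3).
\end{align*}
So for every unit vector $a\in\R^3$, the oscillation of $a\cdot U$ on $B_T(x)$ is at least $cT$. With the Lipschitz bound and the Poincar\'e inequality, this gives $\fint_{B_{2RT}(x)}|\nabla(a\cdot U)|^2\ge c(R)$. After a bounded linear change, the average of the Gram matrix of $U$ is the identity. Then \eqref{e:HessU} gives \eqref{e:map} for $U$ on $B_{2RT}(x)$.

Let $u$ be the harmonic replacement of $U$ on $B_{2RT}(x)$; for $i\ge i_0(T)$ this ball is small compared with $M_i$. The Dirichlet Poincar\'e inequality and \eqref{e:HessU} give $\fint|\nabla(u-U)|^2\le C(R)\eta$. For a cutoff function $\chi$, the Bochner formula gives
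\begin{align*}
\int\chi^2|\nabla^2(u-U)|^2\le C\int\big(\chi^2|\Delta U|^2+|\nabla\chi|^2|\nabla(u-U)|^2\big).
\end{align*}
This proves \eqref{e:map}.
\end{proof}

\begin{proposition}[$\epsilon$-regularity]\label{p:eps}
If $T$ is large enough and $i\ge i_0(T)$, then
\begin{align*}
x\in\Omega\ \text{ and }\ N(x)\ge1-T^{-1.1}\qquad\Longrightarrow\qquad B_T(x)\subset\Omega.
\end{align*}
\end{proposition}

\begin{proof}
We consider a sequence of such points $x$ with $T\to\infty$ and $i\ge i_0(T)$, and show that the conclusion eventually holds. All limits refer to this sequence.

First apply Lemma \ref{l:map} with $\rho=bT$ and $R=1$, so that $\eta\le CT^{-0.99}$. By \eqref{e:elliptic}, on $B_{T/2}(x)$ we have
\begin{align*}
|H-\Id|+T|\nabla^2u|+T^2|\Rm|\le CT^{-0.49}.
\end{align*}
At points of $B_{bT}(x)$ the holonomy $A$ lies in ${\rm SO}(4)$, and it fixes the three vectors $\nabla u^a$ up to $CT^{-1.49}$. Hence $|A-\Id|\le CT^{-1.49}$. So all points of $B_{bT}(x)$ are $(T^{0.8},T^{1.1})$-regular.

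Now apply Lemma \ref{l:map} again, with $\rho=T^{1.1}$ and $\eta=T^{-1.09}$. Let $R\to\infty$ slowly. Since $V(x,T)$ is comparable to $T^3$, we obtain harmonic maps with
\begin{align}\label{e:nomass}
\int_{B_{RT}(x)}|\nabla^2u|^2\le C(R)T^{-0.09}\to0,
\end{align}
and with $H\to\Id$ in the mean on every ball of radius $T$ in $B_{RT}(x)$.

Let $y$ be any sequence of points with $d(x,y)/T$ bounded. The limit at scale $T$ is collapsed and splits off $\R^3$, so it is $\R^3$ by (C2). After rescaling $T$ to $1$, the number $f_i$ in Lemma \ref{l:split} is comparable to $1/T$, and \eqref{e:nomass} becomes \eqref{e:Dini} with only the second term. Returning to the original scale, the lemma says that $(M_i,f^{-2}g_i,y)\to\R^3\times S^1_1$ smoothly, where
\begin{align*}
f=\frac{V(y,T)}{\omega_3T^3}=(1+o(1))\frac{V(x,T)}{\omega_3T^3}.
\end{align*}
By the hypothesis and \eqref{e:key} we have $\ell(x)\to1$. Taking $y=x$ shows that $f\to1$. Thus $\ell(y)\to1$, the holonomy of the shortest loop at $y$ tends to $\Id$, and $r_\Rm(y)\to\infty$.

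We claim that $r_\Rm(y)/T\to\infty$. If not, pass to a subsequence on which this ratio is bounded. The usual point-picking lets us assume in addition that $r_\Rm\ge r/2$ on $B_{3r}(y)$, where $r=r_\Rm(y)$. By Lemma \ref{l:split}(2) and \eqref{e:nomass},
\begin{align*}
\fint_{B_{3r}(y)}\big(|H-\Id|+r^2|\nabla^2u|^2\big)\to0.
\end{align*}
Then \eqref{e:elliptic} gives $|\Rm|=o(r^{-2})$ on $B_{2r}(y)$, which contradicts the definition of $r$.

We can now apply \eqref{e:elliptic} at scale $T$ to get $|\nabla^2u|=o(1/T)$ on $B_T(y)$. As above, $|A-\Id|=o(1/T)$ at $y$.

It remains to exclude other loops. Let $\widetilde B$ be the ball of radius $T/5$ in the local cover at $y$. It is almost flat at scale $T$, and $\gamma$ is almost a unit translation. So $\widetilde B/\langle\gamma\rangle$ has volume $(1+o(1))\omega_3(T/5)^3$. Since $f\to1$, so does its image $B_{T/5}(y)$. If some loop of length at most $T/10$ were not a power of $\gamma$, then $B_{T/20}(y)$ would be covered twice. This is impossible, and therefore $y\in\Omega$.
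\end{proof}

\subsection{Proving Theorem \ref{t:main}}\label{ss:proof}
Fix $T$ large, and then $i$ large. By Proposition \ref{p:top}(1), the set
\begin{align*}
K=\{x\in\Omega:\ N(x)\ge1-T^{-1.1}\}
\end{align*}
contains a point with $N\ge1-\frac12T^{-1.1}$. By Proposition \ref{p:eps}, $K$ is compact. So $N$ attains its supremum $N_*$ over $\Omega$, and $v=N_*-N$ is nonnegative on $\Omega$.

If $X$ were exactly Killing, the strong maximum principle would now finish the proof. We use a quantitative version of it. Put
\begin{align*}
\varrho(x)=\min\{r_\Rm(x),\ d(x,M_i\setminus\Omega)\}.
\end{align*}
Since $M_i$ is not flat, $\varrho$ is finite. It is $1$-Lipschitz, and $\varrho\ge T$ on $K$ by Proposition \ref{p:eps}. Consider the set
\begin{align*}
Z=\{x\in\Omega:\ \varrho(x)\ge T/4,\ \ v(x)\le\varrho(x)^{-m}\}.
\end{align*}
It contains the maximum points of $N$. Since $m\ge2$ it is contained in $K$, and so $\varrho\ge T$ on $Z$. The following claim therefore gives a contradiction.

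\medskip
\noindent\textbf{Claim.} For every $x\in Z$ there is $x'\in Z$ with $\varrho(x')\le\frac34\varrho(x)$.
\medskip

Put $r=\varrho(x)$. By Lemma \ref{l:Killing},
\begin{align}\label{e:super}
\Delta v\le-2|\nabla X|^2+Cr^{-2m-2}\qquad\text{on }\{\varrho\ge r/4\}.
\end{align}

Suppose first that $\varrho>r/2$ on $B_{8r}(x)$. Then \eqref{e:Harnack} gives $\fint_{B_{4r}(x)}v\le Cr^{-m}$. Integrating \eqref{e:super} against a Cheeger-Colding cutoff function gives $\fint_{B_{3r}(x)}|\nabla X|^2\le Cr^{-m-2}$. We interpolate this with the bounds $|\nabla^jX|\le C_jr^{-j}$ and use \eqref{e:RmX}. For $T$ large we get $|\Rm|\le(2r)^{-2}$ on $B_{2r}(x)$. This ball lies in $\Omega$, so $\varrho(x)\ge2r$, which is absurd.

Hence there is a point $z$ with $\varrho(z)=r/2$ and $d(x,z)\le8r$. Take such a point closest to $x$. Then $\varrho\ge r/2$ along a minimizing geodesic from $x$ to $z$. Apply \eqref{e:Harnack} along a chain of overlapping balls of radius $r/20$ centered on this geodesic. The number of balls is universally bounded, so
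\begin{align*}
\fint_{B_{r/20}(z)}v\le C_1r^{-m}+Cr^{-2m}\le2C_1r^{-m},
\end{align*}
where $C_1$ is universal. We choose $m$ so that $(4/3)^m\ge2C_1$. Then there is $x'\in B_{r/20}(z)$ with $v(x')\le(3r/4)^{-m}$. Since $r/4\le\varrho(x')\le3r/4$, this point belongs to $Z$. This proves the claim and the theorem.\qed

\subsection{Proving Corollary \ref{c:limit}}
Each point $z\in X$ has a radius $r(z)$ for which \eqref{e:hyp} holds with $\epsilon/10$ in place of $\epsilon$. With the same radius, it holds with $\epsilon/2$ on a neighborhood of $z$. Finitely many of these neighborhoods cover $X$. Hence $M_i$ satisfies the hypothesis of Theorem \ref{t:main} for large $i$.\qed

\section{Examples}\label{s:examples}

We recall three known examples, which show the role of each hypothesis.

\subsection{Almost Ricci-flat metrics}
Anderson \cite{An92} replaces a neighborhood of a short circle in a flat $T^3\times S^1$ by a piece of the Riemannian Schwarzschild metric. This gives metrics with $|\Ric|\to0$ which converge to $T^3$, on a closed $4$-manifold with $\chi>0$. So Theorem \ref{t:main} does not extend to almost Ricci-flat metrics.

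\subsection{K3 surfaces}
Foscolo \cite{Fo} constructs Ricci-flat metrics on the K3 surface which converge to $T^3/\{\pm1\}$. They satisfy \eqref{e:hyp} outside arbitrarily small neighborhoods of eight points. So the hypothesis is needed at every point.

\subsection{The Taub-NUT metric}
The Taub-NUT space is complete, Ricci-flat and asymptotic to $\R^3$, so it satisfies \eqref{e:hyp} everywhere. Thus compactness is needed; here the supremum of $\ell$ is not attained. If this supremum is normalized to be $1$, then $1-\ell$ is comparable to $1/T$ at distance $T$ from the center. Consequently the exponent $1.1$ in Proposition \ref{p:eps} could not be replaced by one smaller than $1$ in any such local estimate.

\section{Further discussion}\label{s:discussion}

The natural next question is whether $\chi$ is universally bounded for all closed Ricci-flat $4$-manifolds. For this one has to understand singular limits, and limits of dimension one and two. Theorem \ref{t:entropy} and Proposition \ref{p:mono} hold in all these cases. What is lost is Proposition \ref{p:top}(2).

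Suppose that the base is a $3$-dimensional cone with volume ratio $\theta<1$, and that the circle has constant length $L$. Then the value of $q$ at the vertex is $\log L+\log(1/\theta)$, which allows the circle to be longer near the vertex. This does happen for the Atiyah-Hitchin metric, whose asymptotic cone is $\R^3/\{\pm1\}$. We expect that it cannot happen along singular lines, but we have not proved this.

\begin{thebibliography}{99}

\bibitem{An90} M. T. Anderson, \emph{Convergence and rigidity of manifolds under Ricci curvature bounds}, Invent. Math. 102 (1990), 429--445.

\bibitem{An92} M. T. Anderson, \emph{Hausdorff perturbations of Ricci-flat manifolds and the splitting theorem}, Duke Math. J. 68 (1992), 67--82.

\bibitem{BaLe} D. Bakry and M. Ledoux, \emph{A logarithmic Sobolev form of the Li-Yau parabolic inequality}, Rev. Mat. Iberoam. 22 (2006), 683--702.

\bibitem{BGHZ} C. Brena, N. Gigli, S. Honda and X. Zhu, \emph{Weakly non-collapsed RCD spaces are strongly non-collapsed}, J. Reine Angew. Math. 794 (2023), 215--252.

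\bibitem{BuKa} P. Buser and H. Karcher, \emph{Gromov's almost flat manifolds}, Ast\'erisque 81 (1981).

\bibitem{ChCo0} J. Cheeger and T. H. Colding, \emph{Lower bounds on Ricci curvature and the almost rigidity of warped products}, Ann. of Math. 144 (1996), 189--237.

\bibitem{ChCo1} J. Cheeger and T. H. Colding, \emph{On the structure of spaces with Ricci curvature bounded below. I}, J. Differential Geom. 46 (1997), 406--480.

\bibitem{ChCo3} J. Cheeger and T. H. Colding, \emph{On the structure of spaces with Ricci curvature bounded below. III}, J. Differential Geom. 54 (2000), 37--74.

\bibitem{ChNa} J. Cheeger and A. Naber, \emph{Regularity of Einstein manifolds and the codimension 4 conjecture}, Ann. of Math. 182 (2015), 1093--1165.

\bibitem{ChTi} J. Cheeger and G. Tian, \emph{Curvature and injectivity radius estimates for Einstein 4-manifolds}, J. Amer. Math. Soc. 19 (2006), 487--525.

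\bibitem{Di} Y. Ding, \emph{Heat kernels and Green's functions on limit spaces}, Comm. Anal. Geom. 10 (2002), 475--514.

\bibitem{Fo} L. Foscolo, \emph{ALF gravitational instantons and collapsing Ricci-flat metrics on the K3 surface}, J. Differential Geom. 112 (2019), 79--120.

\bibitem{GeJi} H. Ge and W. Jiang, \emph{$\epsilon$-regularity for shrinking Ricci solitons and Ricci flows}, Geom. Funct. Anal. 27 (2017), 1231--1256.

\bibitem{Ha} R. S. Hamilton, \emph{A matrix Harnack estimate for the heat equation}, Comm. Anal. Geom. 1 (1993), 113--126.

\bibitem{LiYa} P. Li and S.-T. Yau, \emph{On the parabolic kernel of the Schr\"odinger operator}, Acta Math. 156 (1986), 153--201.

\bibitem{Lo} J. Lott, \emph{The collapsing geometry of almost Ricci-flat 4-manifolds}, Comment. Math. Helv. 95 (2020), 79--98.

\bibitem{Mi} V. Minerbe, \emph{A mass for ALF manifolds}, Comm. Math. Phys. 289 (2009), 925--955.

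\bibitem{Ni} L. Ni, \emph{The entropy formula for linear heat equation}, J. Geom. Anal. 14 (2004), 87--100.

\bibitem{Oz} T. Ozuch, \emph{Positive Einstein metrics on infinitely many four-manifolds}, arXiv:2610.08052.

\bibitem{Pe} G. Perelman, \emph{The entropy formula for the Ricci flow and its geometric applications}, arXiv:math/0211159.

\bibitem{Ro} X. Rong, \emph{A Bochner theorem and applications}, Duke Math. J. 91 (1998), 381--392.

\bibitem{SuZh} S. Sun and R. Zhang, \emph{Collapsing geometry of hyperk\"ahler 4-manifolds and applications}, Acta Math. 233 (2024); arXiv:2108.12991.

\end{thebibliography}

\end{document}
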